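\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\title[Common preperiodic points in large degree]{Common preperiodic points of $z^d+a$ and $z^d+b$\\ in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P05; Secondary: 37P30, 37F10, 11G50.}

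\begin{document}

\begin{abstract}
Given distinct complex numbers $a$ and $b$, we show that $z^d+a$ and $z^d+b$ have at most $8d$ common preperiodic points in $\C$ once $d$ exceeds an absolute constant. The bound is attained when $30$ divides $d$. This determines, for the unicritical family, the growth of the constant in the uniformity conjecture of DeMarco, Krieger and Ye, and it gives the exact constant in infinitely many degrees. The same bound holds for points of small canonical height, with a threshold of optimal order. The main step is a bounded height theorem in two variables for equations between large powers.
\end{abstract}
\maketitle

\section{Introduction}

Let $f,g\in\C[z]$ be polynomials of degree $d\ge2$, and let $\PrePer(f)$ and $\PrePer(g)$ be their sets of preperiodic points in $\C$. By theorems of Baker--DeMarco \cite{BD} and Yuan--Zhang \cite{YZ}, these sets either coincide or have finite intersection. DeMarco, Krieger and Ye \cite[Conjecture 1.4]{DKY} conjectured, for all rational maps, that a finite intersection has size bounded in terms of $d$ alone, and they obtained the bound $10^{103}$ for the family $z^2+c$. After progress in \cite{MS,DM24,GY}, the conjecture was recently proved by Ji--Yap \cite{JY} and by DeMarco--Mavraki \cite{DM26}.

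These results do not determine the size of the optimal bound, which is the subject of a question of Doyle and Hyde \cite[Question 1.2]{DHy}. They showed that two polynomials of degree at most $d$ can share $d^2+4d+1$ preperiodic points without sharing all of them, using pairs that differ by a constant. In this paper we treat the question for the family $f_{d,c}(z)=z^d+c$. In what follows,
\[
B(d):=\sup\Big\{\big|\PrePer(f_{d,a})\cap\PrePer(f_{d,b})\big|\;:\;a,b\in\C,\ a\ne b\Big\}.
\]

\begin{thm}\label{thm:main}
There is an absolute constant $D$ such that the following statements hold.
\begin{enumerate}
\item[\textup{(1)}] If $d\ge D$, then for all distinct $a,b\in\C$ we have
\[
\big|\PrePer(z^d+a)\cap\PrePer(z^d+b)\big|\le 8d.
\]
\item[\textup{(2)}] If $30\mid d$, then there are distinct $a,b\in\Qbar$ for which $z^d+a$ and $z^d+b$ have at least $8d$ common preperiodic points.
\end{enumerate}
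In particular, $B(d)=8d$ for every sufficiently large multiple $d$ of $30$.
\end{thm}

Some restriction on $d$ is needed in (1), since $B(2)\ge26$ by an example of Hyde \cite{DKY,DHy}. Using \cite{JY} or \cite{DM26} for the finitely many remaining degrees, we get the order of growth of $B(d)$.

\begin{cor}\label{cor:all}
There is an absolute constant $C$ such that $d\le B(d)\le Cd$ for all $d\ge2$. Moreover, $\limsup_{d\to\infty}B(d)/d=8$.
\end{cor}

Linear growth is special to characteristic zero. In characteristic $p$, two maps of the same family with different sets of preperiodic points can share $d(d-1)$ of them; see Remark \ref{rem:charp}.

We deduce Theorem \ref{thm:main}(1) from a statement of Bogomolov type. Here $h$ is the absolute logarithmic Weil height and $\hat h_f$ is the canonical height of $f$.

\begin{thm}\label{thm:small}
There are absolute constants $\delta>0$ and $D$ such that, for all $d\ge D$ and all distinct $a,b\in\Qbar$, at most $8d$ points $z\in\Qbar$ satisfy
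\begin{equation}\label{eq:small}
\hat h_{f_{d,a}}(z)+\hat h_{f_{d,b}}(z)\le \delta\cdot\frac{d+h(a)+h(b)}{d^2}.
\end{equation}
\end{thm}

\begin{remark}
The threshold in \eqref{eq:small} is optimal apart from the value of $\delta$. Indeed, if $b=a+1$, then \eqref{eq:canonical} below shows that every $z\in\PrePer(f_{d,a})$ has $\hat h_{f_{d,b}}(z)=O\big((d+h(a))/d^2\big)$. By \cite[Theorem 1]{PST}, the right side of \eqref{eq:small} is also a lower bound for the Arakelov--Zhang pairing of the two maps; compare with the bounds for $d=2$ in \cite{DKY}.
\end{remark}

The factor $d$ in Theorem \ref{thm:main} comes from the rotations about the common critical point. When the critical points differ, part of the argument gives an absolute bound, even for unequal degrees, provided that the parameters are not too large.

\begin{thm}\label{thm:centers}
For every $\kappa>0$ there is a constant $D(\kappa)$ with the following property. Let $f,g\in\C[z]$ be affinely conjugate to $z^d+a$ and $z^e+b$, where $d,e\ge D(\kappa)$ and where $a,b\in\Qbar$ satisfy $h(a)\le\kappa d$ and $h(b)\le\kappa e$. If the finite critical points of $f$ and $g$ are distinct, then $|\PrePer(f)\cap\PrePer(g)|\le8$.
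\end{thm}

Unlike the proof in \cite{DKY}, ours uses no equidistribution theorem. If $u$ and $w$ are preperiodic for $f=f_{d,a}$, then $u^d-w^d=f(u)-f(w)$ has much smaller height than a typical difference of $d$th powers. Doyle and Hindes \cite{DHi24,DHi25} combined the smallness of these differences with the $abc$-conjecture, and with linear forms in logarithms, to study the rational preperiodic points of one map of large degree. Here the points range over all of $\Qbar$, so a different Diophantine input is needed. A second map produces parallelograms whose vertices have $d$th powers that are close in the above sense, and we prove that such a parallelogram has bounded height after scaling (Proposition \ref{prop:parallelogram}). The proof carries the method of Amoroso, Masser and Zannier \cite{AMZ} from curves to the plane, and it ends with an application of their theorem. Once the height is bounded, the number $8$ appears as the number of intersection points of two pairs of concentric circles.

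We have not computed $D$, and we do not determine the exact value of $B(d)$ when $30\nmid d$.

The paper is organized as follows. Section \ref{sec:powers} contains the Diophantine results. In Section \ref{sec:common} we apply them to dynamics and construct the extremal examples.

\section{Differences of powers}\label{sec:powers}

We first fix some notation. We write $\mu_d$ for the group of $d$th roots of unity. The height $h(Q)$ of a nonzero polynomial $Q$ over $\Qbar$ is the height of its coefficient vector as a projective point. If $Q$ has one variable, then
\begin{equation}\label{eq:root}
Q(\sigma)=0\quad\Longrightarrow\quad h(\sigma)\le h(Q)+\log2 .
\end{equation}
For $F\in\Z[X_1,X_2]$, we let $\deg F$ be the total degree, $\|F\|$ the sum of the absolute values of the coefficients, and $\ord_PF$ the order of vanishing at a point $P$. For $j=(j_1,j_2)$ we put $|j|=j_1+j_2$ and
\[
\partial_j=\frac{1}{j_1!\,j_2!}\,\frac{\partial^{|j|}}{\partial X_1^{j_1}\partial X_2^{j_2}} .
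\]
This operator preserves $\Z[X_1,X_2]$, and $\|\partial_jF\|\le2^{\deg F}\|F\|$.

\begin{defin}
Let $S\subset\Qbar$ be a nonempty finite set. We put $h(S)=\max_{x\in S}h(x)$ and
\[
\eta_d(S):=\max\bigg\{h\Big(\frac{w_1^d-w_2^d}{w_3^d-w_4^d}\Big)\;:\;w_1,\dots,w_4\in S,\ w_3^d\ne w_4^d\bigg\},
\]
with $\eta_d(S)=0$ if all elements of $S$ have the same $d$th power.
\end{defin}

The quantity $\eta_d(S)$ is unchanged when $S$ is scaled, and it does not increase on passing to a subset. Trivially $\eta_d(S)=O\big(d(1+h(S))\big)$. The goal of this section is to show that a set of the form $S\cup(S-1)$ cannot improve on this bound by more than a constant factor once $|S|\ge9$.

\begin{thm}\label{thm:eight}
There are absolute constants $\delta_0>0$ and $D_0$ such that the following holds. If $d\ge D_0$ and $S\subset\Qbar$ is a nonempty finite set with
\[
\eta_d\big(S\cup(S-1)\big)\le\delta_0\,d\,\big(1+h(S)\big),
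\]
then $|S|\le8$.
\end{thm}

We start with sets of bounded height, for which a single complex embedding suffices.

\begin{prop}\label{prop:circles}
For every $\kappa>0$ there are constants $\epsilon(\kappa)>0$ and $D_1(\kappa)$ such that the following holds. If $d,e\ge D_1(\kappa)$ and $S\subset\Qbar$ is a nonempty finite set with
\[
h(S)\le\kappa,\qquad \eta_d(S)\le\epsilon(\kappa)d,\qquad \eta_e(S-1)\le\epsilon(\kappa)e,
\]
then $|S|\le8$.
\end{prop}

\begin{proof}
Otherwise there are integers $d_n,e_n\to\infty$ and sets $S_n$ of nine elements with $h(S_n)\le\kappa$, $\eta_{d_n}(S_n)=o(d_n)$ and $\eta_{e_n}(S_n-1)=o(e_n)$.

Let $\alpha_1,\dots,\alpha_m$ be nonzero elements of a number field. The average of $\big|\log|\iota\alpha_i|\big|$ over the complex embeddings $\iota$ of the field is at most $2h(\alpha_i)$. Averaging the sum of the quotients $\big|\log|\iota\alpha_i|\big|/(2h(\alpha_i)+1)$, we find one embedding $\iota$ with
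\[
\big|\log|\iota\alpha_i|\big|\le m\big(2h(\alpha_i)+1\big)\qquad\text{for all } i.
\]
We apply this to the nonzero numbers among the elements of $S_n$, their differences, and the ratios that define $\eta_{d_n}(S_n)$ and $\eta_{e_n}(S_n-1)$. The length $m$ of this list is bounded. We view $S_n$ as a subset of $\C$ through the resulting embedding. Then the sets $S_n$ are uniformly bounded and their points are uniformly separated. Along a subsequence they converge to a set $S_\infty$ of nine distinct complex numbers.

We claim that $|x|$ takes at most two values on $S_\infty$. If not, there are $u_n,v_n,w_n\in S_n$ with $\lim|u_n|<\lim|v_n|<\lim|w_n|$. For large $n$ the ratio
\[
\frac{u_n^{d_n}-v_n^{d_n}}{w_n^{d_n}-v_n^{d_n}}
\]
is then defined and nonzero, and its absolute value is at most $\exp(-cd_n)$ for some fixed $c>0$. By the choice of embedding, its absolute value is at least $\exp(-o(d_n))$. This proves the claim. In the same way, $|x-1|$ takes at most two values on $S_\infty$.

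Thus each point of $S_\infty$ lies on one of two circles centered at $0$ and on one of two circles centered at $1$, where we allow radius zero. Circles with distinct centers have at most two common points. Hence $|S_\infty|\le8$, a contradiction.
\end{proof}

It remains to bound the height. We use the three-term case of \cite[Theorem 1.4]{AMZ}, numbered as in the arXiv version. For the functions $s,1-s,1$ on $\mathbb{P}^1$, bounds of this kind go back to Pad\'e approximation; see \cite{BS}.

\begin{thm}[Amoroso--Masser--Zannier]\label{thm:AMZ}
Let $\mathcal C$ be a smooth projective curve over $\Qbar$, and let $h_{\mathcal C}$ be a height attached to a divisor of degree one. Let $\psi_1,\psi_2,\psi_3$ be nonzero rational functions on $\mathcal C$ such that some ratio $\psi_i/\psi_j$ is nonconstant. Then there is a constant $C$ with the following property. If $d\ge C$, $\alpha=(\alpha_1:\alpha_2:\alpha_3)\in\mathbb{P}^2(\Qbar)$, and $P\in\mathcal C(\Qbar)$ satisfy
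\[
\alpha_1\psi_1(P)^d+\alpha_2\psi_2(P)^d+\alpha_3\psi_3(P)^d=0
\]
with all three terms nonzero, then $h_{\mathcal C}(P)\le 3h(\alpha)/d+C$.
\end{thm}

The constant in Theorem \ref{thm:AMZ} depends on the curve, so we must place our points on finitely many curves that do not depend on $d$. The next lemma does this. It is an elementary instance of the principle behind Faltings' product theorem \cite{Fa}.

\begin{lem}\label{lem:mult}
For every $c\ge1$ there is a finite set $\mathcal F(c)$ of nonzero polynomials in $\Z[X_1,X_2]$ with the following property. Suppose that an integer $n\ge1$, a nonzero $W\in\Z[X_1,X_2]$, and a point $P\in\Qbar^2$ satisfy
\[
\deg W\le cn,\qquad \log\|W\|\le cn,\qquad \ord_PW\ge2n.
\]
Then $F(P)=0$ for some $F\in\mathcal F(c)$.
\end{lem}

\begin{proof}
The Mahler measure $\mathrm M$ is multiplicative, and every nonzero $F\in\Z[X_1,X_2]$ satisfies $1\le \mathrm M(F)\le\|F\|\le4^{\deg F}\mathrm M(F)$; see \cite[\S1.6]{BG}. This has the following consequence.
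\begin{itemize}
\item[$(*)$] If $F^m$ divides a nonzero $G$ in $\Z[X_1,X_2]$, and if $\deg G\le c'm$ and $\log\|G\|\le c'm$, then $F$ belongs to a finite set depending only on $c'$.
\end{itemize}
In the rest of the proof, implied constants depend only on $c$.

Let $U$ be the product, with multiplicities, of the irreducible factors of $W$ in $\Z[X_1,X_2]$ that vanish at $P$. If one of the multiplicities is at least $n$, we are done by $(*)$. So assume that they are all less than $n$. We have $\ord_PU\ge2n$, $\deg U\le cn$ and $\log\|U\|=O(n)$.

For each irreducible factor $F$ of $U$, some $\partial_jU$ with $|j|<n$ is not divisible by $F$. Hence the rational vectors $(\lambda_j)$ for which $F$ divides
\[
V=\sum_{|j|<n}\lambda_j\,\partial_jU
\]
form a proper subspace. There are at most $cn$ such subspaces, so their union lies in a hypersurface of degree at most $cn$. We can therefore avoid all of them with integers $0\le\lambda_j\le cn$. For this choice, $U$ and $V$ have no common nonconstant factor, and
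\[
\ord_PV\ge n,\qquad \deg V\le cn,\qquad \log\|V\|=O(n).
\]

Write $P=(x_1,x_2)$. Since $U$ and $V$ are coprime and vanish at $P$, at least one of them involves $X_2$. Their resultant $G=\Res_{X_2}(U,V)\in\Z[X_1]$ is nonzero. The Sylvester determinant gives $\deg G=O(n^2)$ and $\log\|G\|\le cn(\log\|U\|+\log\|V\|)=O(n^2)$. The order of $G$ at $x_1$ is at least the intersection multiplicity of $U$ and $V$ at $P$, which is at least $\ord_PU\cdot\ord_PV\ge n^2$. So if $F\in\Z[X_1]$ is the minimal polynomial of $x_1$, then $F^{n^2}$ divides $G$, and $(*)$ applies.
\end{proof}

We can now prove the bounded height theorem.

\begin{prop}\label{prop:parallelogram}
There are absolute constants $C_1\ge1$ and $D_2$ such that the following holds. Let $d\ge D_2$, let $x_1,x_2\in\Qbar\smallsetminus\{0,1\}$ with $x_2\notin\{x_1,1-x_1\}$, and put $\eta=\eta_d(\{x_1,x_1-1,x_2,x_2-1\})$. Then
\[
\max\{h(x_1),h(x_2)\}\le C_1\Big(1+\frac{\eta}{d}\Big).
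\]
\end{prop}

\begin{proof}
All implied constants are absolute, and $d$ is taken to be large. By symmetry we may assume that $H:=h(x_1)\ge h(x_2)$. Put
\[
P=(x_1,x_2),\qquad(\ell_1,\ell_2,\ell_3,\ell_4)=(X_1,\,X_1-1,\,X_2,\,X_2-1),\qquad z_i=\ell_i(P)\ne0 .
\]
If $u,v,w\in\{z_1,\dots,z_4\}$ have distinct $d$th powers, then
\begin{equation}\label{eq:three}
(v^d-w^d)\,u^d+(w^d-u^d)\,v^d+(u^d-v^d)\,w^d=0 .
\end{equation}
The three terms are nonzero, and the three coefficients define a projective point of height at most $2\eta$. We distinguish cases according to the number of pairs $i<j$ with $z_i^d=z_j^d$.

\medskip
\noindent\emph{Case 1: there are at least two such pairs.}
Each pair puts $P$ on a line $\ell_i=\zeta\ell_j$ with $\zeta\in\mu_d$. The pairs $(1,2)$ and $(3,4)$ give a vertical and a horizontal line, respectively. The other four pairs give lines that are neither vertical nor horizontal, and each pair forces its line through a different vertex of the unit square. Two of these lines can thus coincide only along a diagonal of the square. By hypothesis $P$ lies on neither diagonal. So $P$ is the intersection of two distinct lines with coefficients of bounded height, and $H=O(1)$.

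\medskip
\noindent\emph{Case 2: there is exactly one such pair.}
We have $z_1-z_2-z_3+z_4=0$. No two terms of this sum cancel, because the sum of any two is $\pm1$, $\pm(x_1-x_2)$ or $\pm(x_1+x_2-1)$. Merging the two terms that belong to our pair gives a relation
\[
\gamma u\pm v\pm w=0,\qquad\gamma\ne0,\quad h(\gamma)\le\log2,
\]
where $u,v,w\in\{z_1,\dots,z_4\}$ have distinct $d$th powers. For suitable signs, $s=\pm\gamma u/w$ satisfies $1-s=\pm v/w$. Then \eqref{eq:three} becomes
\[
\alpha_1s^d+\alpha_2(1-s)^d+\alpha_3=0,\qquad h(\alpha)\le2\eta+d\log2 .
\]
Theorem \ref{thm:AMZ} on $\mathbb{P}^1$ gives $h(s)=O(1+\eta/d)$. The same bound follows for all ratios $z_i/z_j$, and hence for $x_1=(1-z_2/z_1)^{-1}$.

\medskip
\noindent\emph{Case 3: the four powers $z_i^d$ are distinct.}
Put
\[
\Delta=z_2^d-z_1^d,\qquad\sigma=\frac{z_1^d}{\Delta},\qquad\rho_i=\frac{z_i^d-z_1^d}{\Delta},
\]
so that $z_i^d=\Delta(\sigma+\rho_i)$. The $\rho_i$ are distinct and have height at most $\eta$. On the other hand, $1/\sigma=(1-1/x_1)^d-1$, so $h(\sigma)\ge dH-O(d)$. If $\sigma$ is a root of a nonzero polynomial $Q$ with
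\begin{equation}\label{eq:lowheight}
h(Q)\le\tfrac12dH+O(d+\eta),
\end{equation}
then \eqref{eq:root} gives $H=O(1+\eta/d)$, as required. We may therefore assume that no nonzero polynomial for which we verify \eqref{eq:lowheight} below vanishes at $\sigma$.

Let $K=767$, let $L=\lfloor d/8\rfloor$, and let $I=(I_1,\dots,I_4)$ run over the $N=\binom{K+3}{3}$ tuples of nonnegative integers with sum $K$. Define
\[
\phi_I=\prod_{i=1}^4\ell_i^{\,dI_i}\in\Z[X_1,X_2],\qquad q_I(s)=\prod_{i=1}^4(s+\rho_i)^{I_i}\in\Qbar[s].
\]
Then $\deg\phi_I=Kd$, $\|\phi_I\|\le2^{Kd}$, and
\begin{equation}\label{eq:values}
\phi_I(P)=\Delta^Kq_I(\sigma)\ne0 .
\end{equation}
For $I\ne J$ the polynomial $q_I-q_J$ is nonzero and has height $O(1+\eta)$, so it satisfies \eqref{eq:lowheight}. Hence the numbers $\phi_I(P)$ are pairwise distinct.

\smallskip
\emph{Step 1: an auxiliary identity.}
We look for $A_I\in\Z[X_1,X_2]$ of degree at most $L$, not all zero, such that
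\begin{equation}\label{eq:identity}
\sum_IA_I\phi_I=0 .
\end{equation}
This is a linear system whose coefficients are integers of size at most $2^{Kd}$. It has $\binom{Kd+L+2}{2}\le(K+1)^2d^2/2$ equations, and the number of unknowns is
\[
N\binom{L+2}{2}\ge\frac{(K+1)^3}{6}\cdot\frac{d^2}{128}=(K+1)^2d^2 .
\]
Siegel's lemma \cite[Lemma 2.9.1]{BG} gives a solution with $\|A_I\|\le e^{O(d)}$.

Among the nonzero products $A_I\phi_I$, choose a minimal linearly dependent subfamily. Its linear relation is unique up to scaling. By Cramer's rule, the coefficients of this relation may be taken to be minors of order less than $N$, so they are nonzero integers of size $e^{O(d)}$. We absorb them into the $A_I$ and replace the remaining $A_I$ by zero. Then \eqref{eq:identity} and the bounds on $A_I$ still hold. Moreover, the nonzero terms $g_1,\dots,g_r$ of \eqref{eq:identity} now satisfy $2\le r\le N$, and $g_1,\dots,g_{r-1}$ are linearly independent.

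\smallskip
\emph{Step 2: vanishing at $P$.}
For $|j|\le L$, put
\[
B_{I,j}=(\ell_1\ell_2)^{j_1}(\ell_3\ell_4)^{j_2}\,\frac{\partial_j(A_I\phi_I)}{\phi_I}.
\]
By the Leibniz rule, $\partial_j(A_I\phi_I)$ is a sum of $O(d^4)$ terms
\[
\partial_{j'}A_I\cdot\prod_{i=1}^4\binom{dI_i}{k_i}\ell_i^{\,dI_i-k_i},\qquad j'+(k_1+k_2,\,k_3+k_4)=j .
\]
It follows that $B_{I,j}\in\Z[X_1,X_2]$, that $\deg B_{I,j}\le L+|j|\le2L$, and that $\|B_{I,j}\|\le e^{O(d)}$.

Differentiating \eqref{eq:identity} gives $\sum_IB_{I,j}\phi_I=0$. By \eqref{eq:values}, the polynomial
\[
Q_j(s)=\sum_IB_{I,j}(P)\,q_I(s)
\]
vanishes at $\sigma$. If $Q_j$ were nonzero, we would have
\[
h(Q_j)\le2L\,h(1:x_1:x_2)+K\,h(1:\rho_1:\dots:\rho_4)+O(d)\le4LH+O(d+\eta),
\]
which implies \eqref{eq:lowheight}. Hence $Q_j=0$. Every $q_I$ is monic of degree $K$, so the coefficient of $s^K$ gives $\sum_IB_{I,j}(P)=0$. Since the $z_i$ are nonzero, this says that the polynomial
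\[
\Theta=\sum_I\frac{A_I\phi_I}{\phi_I(P)}\in\Qbar[X_1,X_2]
\]
satisfies $\partial_j\Theta(P)=0$ for all $|j|\le L$. Thus $\ord_P\Theta>d/8$.

\smallskip
\emph{Step 3: a Wronskian.}
Substitute $g_r=-g_1-\dots-g_{r-1}$ in $\Theta$. As the numbers $\phi_I(P)$ are distinct, we obtain $\Theta=\theta_1g_1+\dots+\theta_{r-1}g_{r-1}$ with every $\theta_i\ne0$. By the criterion for linear independence in \cite[Proposition 6.3.10]{BG}, there are indices $j(1),\dots,j(r-1)$ with $|j(m)|<m$ such that
\[
W=\det\big(\partial_{j(m)}g_i\big)_{1\le m,i\le r-1}\ne0 .
\]
This polynomial has integer coefficients, $\deg W=O(d)$ and $\log\|W\|=O(d)$. Replacing $g_1$ by $\Theta$ multiplies the determinant by $\theta_1$. Therefore $\ord_PW\ge d/8-N\ge d/10$.

Apply Lemma \ref{lem:mult} with $n=\lfloor d/20\rfloor$ and an absolute constant $c$. It shows that $P$ lies on one of finitely many irreducible plane curves over $\Qbar$, and this list of curves is independent of $d$ and $P$. Let $\mathcal C$ be the smooth projective model of such a curve through $P$, and let $\widetilde P\in\mathcal C$ lie over $P$. The functions $\ell_i$ are nonzero on $\mathcal C$, since they do not vanish at $P$. At least one of $\ell_1/\ell_2$ and $\ell_3/\ell_4$ is nonconstant on $\mathcal C$. Choose three of the $\ell_i$ that include such a pair, and apply Theorem \ref{thm:AMZ} to the corresponding relation \eqref{eq:three}. This gives $h_{\mathcal C}(\widetilde P)\le6\eta/d+O(1)$. Since $x_1$ is the value at $\widetilde P$ of a fixed rational function on $\mathcal C$, we conclude that $H=O(1+\eta/d)$.
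\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm:eight})]
Set $\kappa=2(1+C_1)$ and
\[
\delta_0=\min\Big\{\frac1{2C_1},\frac{\epsilon(\kappa)}{\kappa}\Big\},\qquad D_0=\max\{D_1(\kappa),D_2\}.
\]
Suppose that $|S|\ge9$, and write $\eta=\eta_d(S\cup(S-1))$. Choose $x_1\in S$ of maximal height. If $x_1\in\{0,1\}$, then $h(S)=0$. Otherwise we can apply Proposition \ref{prop:parallelogram} with any $x_2\in S\smallsetminus\{0,1,x_1,1-x_1\}$. In both cases
\[
h(S)\le C_1\Big(1+\frac\eta d\Big)\le C_1+\frac{1+h(S)}2 .
\]
Hence $1+h(S)\le\kappa$ and $\eta\le\epsilon(\kappa)d$. This contradicts Proposition \ref{prop:circles} with $e=d$.
\end{proof}

\section{Common preperiodic points}\label{sec:common}

We now turn to dynamics. The maps $f=f_{d,a}$ and $g=f_{d,b}$ differ by the constant $t=a-b$. A common preperiodic point $z$ therefore gives a preperiodic point $y=f(z)$ of $f$ for which $y-t=g(z)$ is preperiodic for $g$. We will apply Theorem \ref{thm:eight} to the set of quotients $y/t$.

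For $c,z\in\Qbar$ we have $|h(z^d+c)-dh(z)|\le h(c)+\log2$. The usual telescoping argument \cite[\S3.4]{Si} then gives
\begin{equation}\label{eq:canonical}
\big|\hat h_{f_{d,c}}(z)-h(z)\big|\le\frac{h(c)+\log2}{d-1},\qquad\hat h_{f_{d,c}}(f_{d,c}(z))=d\,\hat h_{f_{d,c}}(z).
\end{equation}
Preperiodic points have canonical height zero.

\begin{proof}[(Proof of Theorem \ref{thm:small})]
Take $\delta=\min\{1/160,\ \delta_0/440\}$ and $D=\max\{D_0,\ 1+1/\delta\}$. With $f$, $g$ and $t$ as above, put
\[
T=d+h(a)+h(b),\qquad E=2\delta T .
\]
Then $E\ge1$ and $T/(d-1)\le\delta T$. Let $Y$ be any nonempty finite set of values $f(z)$ at points $z$ satisfying \eqref{eq:small}. Each value has at most $d$ preimages, so it suffices to prove that $|Y|\le8$. Put $S=t^{-1}Y$ and $Z=Y\cup(Y-t)$, so that $\eta_d(S\cup(S-1))=\eta_d(Z)$.

Let $y=f(z)\in Y$. By \eqref{eq:small} and \eqref{eq:canonical}, the four numbers
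\[
y=f(z),\qquad f(y)=f^2(z),\qquad y-t=g(z),\qquad g(y-t)=g^2(z)
\]
have height at most $E$. In particular $h(t)\le3E$. For $w\in Z$, the number $w^d+a$ has the form $f(y)$ or $g(y-t)+t$. Hence
\begin{equation}\label{eq:differences}
h(w^d+a)\le5E\quad\text{and}\quad h(w^d-u^d)\le11E\qquad\text{for all }u,w\in Z .
\end{equation}
It follows that $\eta_d(Z)\le22E$.

If all elements of $Z$ have the same $d$th power, then $\eta_d(Z)=0$ and Theorem \ref{thm:eight} applies. Otherwise choose $u,w\in Z$ with $w\ne0$ and $u^d\ne w^d$. Since $u/t$ and $w/t$ lie in $S\cup(S-1)$, we have $h(u/w)\le2(1+h(S))$. The formula
\[
w^d=\frac{w^d-u^d}{1-(u/w)^d}
\]
and \eqref{eq:differences} give $h(w^d)\le12E+2d(1+h(S))$. Using \eqref{eq:differences} again, and then $b=a-t$, we get
\[
h(a)\le18E+2d(1+h(S)),\qquad h(b)\le22E+2d(1+h(S)).
\]
Thus $T\le40E+5d(1+h(S))$. As $40E\le T/2$, this yields $T\le10d(1+h(S))$. Therefore
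\[
\eta_d\big(S\cup(S-1)\big)\le44\delta T\le\delta_0\,d\,\big(1+h(S)\big),
\]
and Theorem \ref{thm:eight} gives $|Y|=|S|\le8$.
\end{proof}

To attain the bound, we need two pairs of concentric circles whose eight intersection points are all seen from both centers at rational angles. Radii $1$ and $\tau=(1+\sqrt5)/2$ have this property. Table \ref{tab:eight} lists the points. Its entries follow from $2\cos(\pi/3)=1$, $2\cos(\pi/5)=\tau$ and $2\cos(2\pi/5)=1/\tau$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c|}
\hline
$x$ & $e^{\pm\pi i/3}$ & $e^{\pm3\pi i/5}$ & $\tau e^{\pm\pi i/5}$ & $\tau e^{\pm2\pi i/5}$\\
\hline
$x-1$ & $e^{\pm2\pi i/3}$ & $\tau e^{\pm4\pi i/5}$ & $e^{\pm2\pi i/5}$ & $\tau e^{\pm3\pi i/5}$\\
\hline
\end{tabular}
\medskip
\caption{Eight points $x$ for which $x$ and $x-1$ lie in $\mu_{30}\cup\tau\mu_{30}$.}
\label{tab:eight}
\end{table}

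\begin{proof}[(Proof of Theorem \ref{thm:main})]
For algebraic $a$ and $b$, statement (1) follows from Theorem \ref{thm:small}. In general, let $z_1,\dots,z_m\in\C$ be distinct common preperiodic points. Consider the $\Qbar$-subalgebra of $\C$ generated by $a$, $b$, the $z_i$, and the inverses of $a-b$ and of all $z_i-z_j$ with $i\ne j$. By the Nullstellensatz it has a $\Qbar$-algebra homomorphism to $\Qbar$. Such a homomorphism keeps $a$ and $b$ distinct, keeps the $z_i$ distinct, and preserves the polynomial equations that express preperiodicity. Hence $m\le8d$.

For (2), suppose that $30\mid d$. Let $S_0$ be the set of eight points $x$ in Table \ref{tab:eight}, and let $Z_0=\mu_d\cup\tau\mu_d$. Then $S_0\cup(S_0-1)\subseteq Z_0$. Fix distinct $x',x''\in S_0$, and choose $t,a,b\in\Qbar$ with
\[
t^{d-1}=\frac{x''-x'}{\tau^d-1},\qquad a=tx'-t^d,\qquad b=a-t .
\]
Since $t\ne0$, we have $a\ne b$. The map $f=f_{d,a}$ sends $t\mu_d$ to $tx'$, and it sends $t\tau\mu_d$ to $tx'+t^d(\tau^d-1)=tx''$. So the finite set $tZ_0$ is mapped into itself both by $f$ and by $g=f_{d,b}=f-t$. If $f(z)\in tS_0$, then $f(z)$ and $g(z)$ both lie in $tZ_0$. Thus every point of $f^{-1}(tS_0)$ is preperiodic for both maps.

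This set has $8d$ elements unless the critical value $a$ lies in $tS_0$. But
\[
0<|a/t-x'|=|t|^{d-1}\le\frac{2\tau}{\tau^{30}-1}<\frac12,
\]
while distinct points of $S_0$ are more than $1/2$ apart. Hence $a\notin tS_0$.
\end{proof}

\begin{proof}[(Proof of Corollary \ref{cor:all})]
For $\zeta\in\mu_d\smallsetminus\{1\}$, both $z^d+2-2^d$ and $z^d+2\zeta-2^d$ map the set $2\mu_d$ into itself. Hence $B(d)\ge d$.

Next suppose that $f_{d,a}$ and $f_{d,b}$ have the same set $\Pi$ of preperiodic points. Then $\Pi=f_{d,a}(\Pi)=f_{d,b}(\Pi)+(a-b)=\Pi+(a-b)$. Since $\Pi$ is bounded and nonempty, $a=b$. By \cite{JY,DM26}, two rational maps of degree $d$ with different sets of preperiodic points share a number of them that is bounded in terms of $d$. So $B(d)$ is finite for each $d<D$, and the remaining assertions follow from Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rem:charp}
Let $q\ge3$ be a prime power, let $d=q-1$, and work in an algebraic closure of the rational function field $\F_q(u)$. Fix $\theta\in\F_q\smallsetminus\{0,1\}$, and put
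\[
f(z)=z^d+u-u^d,\qquad g(z)=f(z)-\theta u .
\]
Both maps send $\F_q^\times u$ into itself. So the solutions of $f(z)=xu$ with $x\in\F_q\smallsetminus\{0,\theta\}$ are preperiodic for both, and there are $d(d-1)$ of them. The two sets of preperiodic points are different. Indeed, a solution of $f(z)=\theta u$ is preperiodic for $f$, whereas $g(z)=0$ and $g^n(0)$ has degree $d^n$ in $u$ for all $n\ge1$.
\end{remark}

Finally, we treat maps with distinct critical points. Here the hypothesis on the parameters takes the place of Proposition \ref{prop:parallelogram}.

\begin{proof}[(Proof of Theorem \ref{thm:centers})]
Conjugating both maps by one affine map, we may assume that the critical points of $f$ and $g$ are $0$ and $1$. Suppose that $S$ is a set of nine common preperiodic points. There are $\lambda,\lambda'\in\C^\times$ with
\[
\lambda S\subseteq\PrePer(f_{d,a})\qquad\text{and}\qquad\lambda'(S-1)\subseteq\PrePer(f_{e,b}).
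\]
By \eqref{eq:canonical}, all preperiodic points of $f_{d,a}$ and of $f_{e,b}$ have height at most $2\kappa+1$.

Let $x\in S\smallsetminus\{0,1\}$, and choose $x'\in S$ different from $x$. The ratios $u=x'/x$ and $v=(x'-1)/(x-1)$ are distinct algebraic numbers of height at most $4\kappa+2$, and $x=(1-v)/(u-v)$. Hence $S\subset\Qbar$, and $h(S)$ is bounded in terms of $\kappa$.

A difference of $d$th powers of points of $\lambda S$ is also the difference of their images under $f_{d,a}$, and these images are preperiodic. So $\eta_d(S)$ is bounded in terms of $\kappa$, and likewise so is $\eta_e(S-1)$. When $d$ and $e$ are large in terms of $\kappa$, this contradicts Proposition \ref{prop:circles}.
\end{proof}

\end{document}
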